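\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\ab}{{\rm ab}}

\begin{document}

\title[Torsion-free groups with isomorphic $C^*$-algebras]
{Non-Isomorphic Torsion-Free Groups with Isomorphic Reduced $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A torsion-free group need not be determined by its reduced $C^*$-algebra,
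even when it is free. We show that the free group of rank four shares its
reduced $C^*$-algebra with a torsion-free one-relator group which is not
free. We also classify the reduced $C^*$-algebras of countable non-abelian
locally free groups: the abelianization is a complete invariant. Lastly,
$2^{\aleph_1}$ non-isomorphic $\aleph_1$-free groups have the reduced
$C^*$-algebra of the free group of rank $\aleph_1$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\bigskip

\noindent\S0 \quad Introduction
\medskip

\noindent\S1 \quad Cocycles and flows
\begin{enumerate}
\item[{}] [Trace preserving derivations of a free group algebra with
exponentially decaying values generate automorphisms. Cocycles supply such
derivations.]
\end{enumerate}
\medskip

\noindent\S2 \quad A finitely presented example
\begin{enumerate}
\item[{}] [An automorphism of the reduced $C^*$-algebra takes a free
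generator to $a^2b^3$. We then adjoin a root.]
\end{enumerate}
\medskip

\noindent\S3 \quad Independence, the game and locally free groups
\begin{enumerate}
\item[{}] [We play an isomorphism game on independent tuples and obtain the
classification.]
\end{enumerate}
\medskip

\noindent\S4 \quad Groups with ladders
\begin{enumerate}
\item[{}] [A family of $\omega$-sequences codes a stationary set in the
group, and the algebra does not see it.]
\end{enumerate}

\section{Introduction}

\subsection{Motivation}\

A group $G$ acts on $\ell^2(G)$ by left translations. The norm closed
algebra which these operators generate is the reduced $C^*$-algebra
$A(G)=C^*_r(G)$. One calls $G$ \emph{$C^*$-superrigid} when $A(G)\cong A(H)$
implies $G\cong H$. With torsion this fails at once, as $\bbZ/4$ and
$(\bbZ/2)^2$ show. The problem, a $C^*$-algebraic relative of the
isomorphism problem for group rings, is whether every torsion-free group is
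$C^*$-superrigid. A basic test case is that of the free groups $\bbF_n$; see
\cite{ER}.

The answer to both questions is negative. We prove:
\begin{enumerate}
\item[$\boxtimes_1$] for $m\ge2$ the group
$\Gamma_m=\langle a,b,c,d,z\mid a^2b^3=z^m\rangle$ is torsion-free and not
free, yet $A(\Gamma_m)\cong A(\bbF_4)$ (see \ref{fp});
\item[$\boxtimes_2$] if $G,G'$ are countable non-abelian locally free groups,
then $A(G)\cong A(G')$ iff $G^{\ab}\cong G'^{\ab}$; in particular no $\bbF_n$
with $2\le n\le\aleph_0$ is $C^*$-superrigid (see \ref{class}, \ref{free});
\item[$\boxtimes_3$] there are $2^{\aleph_1}$ pairwise non-isomorphic groups
$G$ of cardinality $\aleph_1$, all of whose countable subgroups are free,
with $A(G)\cong A(\bbF_{\aleph_1})$ (see \ref{ladders}).
\end{enumerate}

\subsection{Related Works}\

The earlier results on the problem point in the opposite direction.
Torsion-free abelian groups are $C^*$-superrigid, as are the finitely
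generated torsion-free two-step nilpotent groups (Eckhardt--Raum \cite{ER})
and certain amalgamated free products (Chifan--Ioana \cite{CI}).
Pimsner--Voiculescu \cite{PV} recovered $n$ from $A(\bbF_n)$; by
$\boxtimes_2$ their invariant is complete for non-abelian locally free
groups. Hirshberg--Phillips \cite{HP} have an isomorphism theorem for
infinite reduced free products. I know of no earlier pair of non-isomorphic
torsion-free groups with the same reduced $C^*$-algebra.

The use of $\omega$-sequences in \S4 comes from Shelah's work \cite{Sh} on equivalent
non-isomorphic models, and the game of \S3 resembles one in that work. There the isomorphism player matches sequences which
are independent for a dependence relation, and isomorphisms are defeated by
$\omega$-sequences converging to a limit ordinal. Here the dependence
relation is given by $\ell^2$-cocycles, and we match tuples only up to small
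errors, as in Elliott's intertwining argument. The $\omega$-sequences then
separate the groups without separating their algebras. The groups of \S4 are
of the kind built by Higman \cite{Hi} and Mekler \cite{Me}.

The main analytic device is also borrowed. I know the derivations of
\ref{flow}, for finitely supported cocycles, from OpenAI's preprint on the
isomorphism of the free group factors \cite{OAI}, which I cite from memory.
The same holds for the use of small cocycles to move a long word while hardly
moving the generators (\ref{small}). No result of that preprint is assumed.
Exponentiating trace preserving derivations goes back to Voiculescu
\cite{Vo}.

Three further steps are needed here. We integrate cocycles of infinite
support (\ref{integrate}); this makes the conclusions of \S2 exact. We let
the two factors of a free product move each other in turn (\ref{exchange},
\ref{absorb}, \ref{unique}); this respects the obstruction in $K_1$, which
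von Neumann algebras do not have. And we treat rank two and locally free
groups (\ref{extend}, \ref{small}).

\subsection{Notations and Basic Definitions}\

\begin{notation}
1) We regard $\bbC[G]\subseteq A(G)\subseteq\ell^2(G)$, and
$A(H)\subseteq A(G)$ for $H\le G$. The canonical trace is $\tau$, the
operator norm is $\|\cdot\|$ and the $\ell^p$-norm is $\|\cdot\|_p$. We write
$y\approx_\varepsilon z$ for $\|y-z\|\le\varepsilon$.

\noindent
2) Automorphisms are understood to preserve $\tau$. Since $\tau$ is faithful,
a unital trace preserving $*$-homomorphism $\bbC[G]\to A(H)$ extends to an
embedding of $A(G)$.

\noindent
3) $[a,b]=aba^{-1}b^{-1}$. A group is locally free if its finitely generated
(f.g.) subgroups are free.
\end{notation}

\begin{definition}
A \emph{cocycle} of $F$ is a map $D$ from $F$ to the real valued members of
$\ell^2(F)$ such that $D(gh)=D(g)+gD(h)$. It is \emph{finite} if its values
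are in $\bbR[F]$. If $F$ is free, $D$ may be prescribed arbitrarily on a
basis, and each $D(g)$ depends continuously on those values.
\end{definition}

\begin{fact}\label{facts}
1) {\rm(Haagerup \cite{Ha})} In a f.g.\ free group let $y,z$ be supported on
the words of length $n,m$ respectively. Then $\|y\|\le(n+1)\|y\|_2$. The
product $yz$ is supported on the lengths $n+m-2j$, $0\le j\le\min(n,m)$, and
its part of each length has $\ell^2$-norm at most $\|y\|_2\|z\|_2$.

\noindent
2) {\rm(\cite{DHR}, \cite{Ri})} $A(\bbF_2)$ has stable rank one. Hence its
unitaries of trivial $K_1$-class, commutators among them, are finite products
of exponentials $e^{iS}$ with $S=S^*$.

\noindent
3) {\rm(\cite{PV})} For f.g.\ free $F$, the natural map
$F^{\ab}\to K_1(A(F))$ is an isomorphism.

\noindent
4) {\rm(Lyndon--Sch\"utzenberger \cite{LS})} If $x^ky^l=z^m$ in a free group
and $k,l,m\ge2$, then $x,y$ commute.

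\noindent
5) {\rm(Jaikin-Zapirain \cite{JZ})} Let $H\le F$ be f.g.\ free groups such
that no group between them has smaller rank than $H$. Then $H$ is
$L^2$-independent in $F$. That is, for a basis $g_1,\dots,g_n$ of $H$ the
tuples $(D(g_1),\dots,D(g_n))$, with $D$ a finite cocycle of $F$, are dense
in $\ell^2_{\bbR}(F)^n$.
\end{fact}

Parts (3) and (5) are used only in \S3.

\begin{claim}\label{amalgam}
Let $C$ be a common subgroup of $H,H',L$. A trace preserving isomorphism
$\theta:A(H')\to A(H)$ which fixes $C$ pointwise extends to a trace
preserving isomorphism $A(H'*_CL)\to A(H*_CL)$ which fixes $L$ pointwise.
\end{claim}

\begin{proof}
Together, $\theta$ and the identity of $L$ define a homomorphism from
$H'*_CL$ to the unitaries of $A(H*_CL)$. If $h\in H'\setminus C$ then
$\theta(h)$ is orthogonal to $A(C)$, so it is a norm limit of linear
combinations of members of $H\setminus C$. Hence reduced alternating words go
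to elements of trace zero, and the homomorphism preserves the trace. The
resulting embedding has $A(H)$ and $L$ in its range.
\end{proof}

\section{Cocycles and flows}

In this section $P,F,K$ are f.g.\ free groups, each with a fixed basis.

\begin{definition}
For $y\in\ell^2(P)$ let $y_n=\Pi_ny$ be its part supported on words of length
$n$. For $s>0$ let
\[
N_s(y)=\sum_ne^{sn}\|y_n\|_2,\qquad \cA_s(P)=\{y:N_s(y)<\infty\}.
\]
The members of $\cA(P)=\bigcup_{s>0}\cA_s(P)$ are called \emph{analytic}. A
cocycle is analytic if its values are.
\end{definition}

\begin{claim}\label{analytic}
1) $\cA_s(P)$ is complete and $\bbC[P]$ is dense in it. It is a
$*$-subalgebra of $A(P)$, the inclusion is continuous, and
$N_s(yz)\le C_sN_s(y)N_s(z)$ for some constant $C_s$.

\noindent
2) An injective homomorphism $P\to P'$ maps $\cA(P)$ into $\cA(P')$.

\noindent
3) If $y\in\cA(P)$, $\|y\|<1$ and $(c_k)$ is bounded, then
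$\sum_kc_ky^k\in\cA(P)$. So $\cA(P)$ contains the inverses of its positive
invertible members, and the logarithm of each of its unitaries $z$ with
$\|z-1\|<1$.
\end{claim}

\begin{proof}
1) By \ref{facts}(1), with $C_s=\sum_{j\ge0}e^{-2sj}$.

2) If lengths are multiplied by at most $L$, the image of $y_n$ has
$N_s$-norm at most $(Ln+1)e^{sLn}\|y_n\|_2$.

3) For suitable $R>0$ and $M$ we have $\|(y^k)_n\|_2\le M^ke^{-Rn}$, by (1).
Also $\|(y^k)_n\|_2\le\|y\|^k$. Choose $\beta\in(0,1)$ with
$q=\|y\|^{1-\beta}M^\beta<1$. Then $\|(y^k)_n\|_2\le q^ke^{-\beta Rn}$, so the
series converges in $\cA_s(P)$ for $s<\beta R$.
\end{proof}

\begin{claim}\label{comm}
Every $k\in[K,K]$ is a product $e^{iS_1}\cdots e^{iS_r}$ with
$S_l=S_l^*\in\cA(K)$ and $\tau(S_l)=0$.
\end{claim}

\begin{proof}
Two non-commuting elements of $K$ freely generate a subgroup. So by
\ref{analytic}(2) it suffices to treat $k=[a,b]$ in the free group on $a,b$.
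Let $V$ be the group of products as in the claim. It is normalized by the
group elements.

Apply \ref{facts}(2) and approximate the exponents by self-adjoint members of
the group algebra. We get $[a,b]=e^{iT_1}\cdots e^{iT_r}z$ with the $T_l$
analytic and $\|z-1\|<1$. Then $z$ is analytic, so it is the exponential of
an analytic skew-adjoint element. Subtracting the traces from all the
exponents gives $[a,b]\in\lambda V$ for a scalar $\lambda$.

The embedding $a\mapsto a^2$, $b\mapsto b$ now gives $[a^2,b]\in\lambda V$.
But $[a^2,b]=a[a,b]a^{-1}\cdot[a,b]\in\lambda^2V$. Hence $\lambda\in V$.
\end{proof}

\begin{claim}\label{integrate}
Let $\delta:\bbC[P]\to\cA(P)$ be a $*$-preserving derivation with
$\tau\circ\delta=0$. Then there is a one-parameter group $(\theta_t)$ of
automorphisms of $A(P)$ such that $\frac d{dt}\theta_t(y)=\theta_t(\delta y)$
in norm, for $y\in\bbC[P]$. For such $y$ and small $t$ we have
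$\theta_t(y)=\sum_kt^k\delta^k(y)/k!$.
\end{claim}

\begin{proof}
Let $x$ range over the basis elements and their inverses. Choose $\rho>0$
with all $\delta(x)\in\cA_{4\rho}(P)$.
\begin{enumerate}
\item[$(*)_1$] For some $C$ and all $m,n$, the operator $\Pi_m\delta\Pi_n$ on
$\ell^2(P)$ has norm at most $Cn\,e^{-2\rho|m-n|}$.
\end{enumerate}
[Why? From $\tau\delta(z^*y)=0$ we get
$\langle\delta y,z\rangle=-\langle y,\delta z\rangle$ on $\bbC[P]$. Also
$\delta(1)=0$. So we may assume $m\ge n\ge1$.

Let $y$ be supported on words of length $n$. By the Leibniz rule, $\delta y$
is obtained by choosing a position $j\le n$ in a reduced word $p'xp''$, with
$x$ at that position, and replacing $x$ by a word $\omega$ from the support
of $\delta(x)$. If all of $\omega$ cancels in $p'\omega p''$, the result is
shorter than $n$ and does not concern us. Otherwise
\[
\omega=\alpha\beta\gamma,\qquad p'=p_1\alpha^{-1},\qquad p''=\gamma^{-1}p_2,
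\qquad\beta\text{ non-empty},
\]
and the result is the reduced word $p_1\beta p_2$. It has length $m$ only if
$l=|\omega|$ equals $m-n+1+2|\alpha|+2|\gamma|$.

Fix $j$, $l$ and $|\alpha|$. Then $|\gamma|$ is determined, and the resulting
word determines $p_1,\beta,p_2$. Its coefficient is a sum of terms
\[
y(p_1\alpha^{-1}x\gamma^{-1}p_2)\cdot\delta(x)(\alpha\beta\gamma)
\]
over $(\alpha,x,\gamma)$. Apply Cauchy--Schwarz to this sum, and then sum the
squares over $(p_1,\beta,p_2)$. The contribution has $\ell^2$-norm at most
$\|y\|_2(\sum_x\|\delta(x)_l\|_2^2)^{1/2}\le C'e^{-4\rho l}\|y\|_2$. Therefore
\[
\|\Pi_m\delta\Pi_n\|\le nC'\sum_{l>m-n}(l+1)e^{-4\rho l},
\]
which gives $(*)_1$.]
\begin{enumerate}
\item[$(*)_2$] $\delta$ extends to a derivation of $\cA(P)$. For some $C_1$
and all $0<s\le\rho$ we have
$N_{s/2}(\delta^ky)\le k!\,(2C_1/s)^kN_s(y)$.
\end{enumerate}
[Why? By $(*)_1$, for $s'\le\rho$ we have
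$N_{s'}(\delta y)\le C_1\sum_nne^{s'n}\|y_n\|_2$, where
$C_1=C\sum_{j\in\bbZ}e^{-\rho|j|}$. So for $0<s'<s\le\rho$,
\[
N_{s'}(\delta y)\le\frac{C_1}{e(s-s')}N_s(y).
\]
Thus $\delta$ extends by continuity. Apply the inequality $k$ times with
steps $s/2k$, and use $(k/e)^k\le k!$.]

For $|t|<\rho/2C_1$ and $y\in\bbC[P]$ let
$\theta_t(y)=\sum_kt^k\delta^k(y)/k!$. The series converges absolutely in
$\cA_{\rho/2}(P)$. By the Leibniz rule $\theta_t$ is a unital
$*$-homomorphism, and it preserves $\tau$. So it extends to an isometric
endomorphism of $A(P)$. By $(*)_2$ and density, the same series computes
$\theta_t(y)$ for $y\in\cA_{\rho/2}(P)$ when $|t|<\rho/4C_1$.

Hence for $y\in\bbC[P]$ and $|t|+|t'|<\rho/4C_1$ we have, with absolute
convergence,
\[
\theta_t\theta_{t'}(y)=\sum_{k,l}\frac{t'^kt^l}{k!\,l!}\delta^{k+l}(y)
=\theta_{t+t'}(y).
\]
So the $\theta_t$ are automorphisms and extend to a one-parameter group. The
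derivative at $0$ is $\delta y$, and the group law gives it at every $t$.
\end{proof}

\begin{claim}\label{flow}
Let $D$ be an analytic cocycle of $F$, and let $S=S^*\in\cA(K)$ with
$\tau(S)=0$. For $h\in\cA(F)$ put $S[h]=\sum_{g\in F}h(g)\,gSg^{-1}$. There is
a one-parameter group $(\theta_t)$ of automorphisms of $A(F*K)$, the
\emph{flow of $(D,S)$}, which fixes $A(K)$ pointwise and satisfies, for
$g\in F$:
\begin{enumerate}
\item[$(a)$] $\frac d{dt}\theta_t(g)=\theta_t(iS[D(g)]\,g)$;
\item[$(b)$] if $D(g)=1$ then $\theta_1(g)=e^{iS}g$;
\item[$(c)$] if $S\in\bbC[K]$ then $\|S[h]\|\le2\|S\|_1\|h\|_2$ for every
$h$, and
\[
\|\theta_1(g)-e^{icS}g\|\le2\|S\|_1\|D(g)-c\|_2\qquad(c=0,1).
\]
\end{enumerate}
\end{claim}

\begin{proof}
The elements $gkg^{-1}$ with $g\in F$, $k\in K\setminus\{1\}$ are distinct,
and $gkg^{-1}$ has length $2|g|+|k|$. So $N_s(S[h])\le N_{2s}(h)N_s(S)$. Also
$S[gh]=gS[h]g^{-1}$, and $S[h]$ is self-adjoint for real $h$. Hence
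\[
\delta(g)=iS[D(g)]\,g\quad(g\in F),\qquad\delta(k)=0\quad(k\in K)
\]
defines a $*$-preserving derivation $\bbC[F*K]\to\cA(F*K)$.

We check that $\tau\delta(p)=0$ for $p\in F*K$. By the Leibniz rule,
$\delta(p)p^{-1}$ is supported on conjugates of members of $K$. So
$\tau\delta(p)=0$ unless $p$ is conjugate to some $k\in K$. As $\delta$ is a
derivation and $\tau$ is a trace, $\tau\delta(yz)=\tau\delta(zy)$. So in the
remaining case $\tau\delta(p)=\tau\delta(k)=0$.

Now \ref{integrate} gives the flow and $(a)$. Since $\theta_t(S)=S=S[1]$,
\[
\frac d{dt}\bigl(e^{-ictS}\theta_t(g)\bigr)
=ie^{-ictS}\,\theta_t(S[D(g)-c])\,\theta_t(g).
\]
This proves $(b)$, and reduces $(c)$ to its first inequality. For fixed
$k\ne1$ the elements $gkg^{-1}$, $g\in F$, freely generate a subgroup. So
$\|\sum_gh(g)gkg^{-1}\|\le2\|h\|_2$ by \ref{facts}(1) with $n=1$. Sum over
$k$.
\end{proof}

\section{A finitely presented example}

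\begin{definition}
An element $u$ of a f.g.\ free group $F$ is \emph{regular} if $D(u)=1$ for
some analytic cocycle $D$ of $F$.
\end{definition}

Members of a basis are regular. The point is that there are other regular
elements.

\begin{claim}\label{regular}
In the free group $F$ on $a,b$, the words $a^2b^3$ and $[a,b]$ are regular.
\end{claim}

\begin{proof}
For either word $u$, every cocycle satisfies $D(u)=J_aD(a)+J_bD(b)$, where
\[
\begin{array}{lll}
J_a=1+a,&J_b=a^2(1+b+b^2)&\text{for }u=a^2b^3,\\[2pt]
J_a=1-aba^{-1},&J_b=(1-[a,b]a^{-1})a&\text{for }u=[a,b].
\end{array}
\]
Let $Q=J_aJ_a^*+J_bJ_b^*$. If $Q$ is invertible, then $Q^{-1}$ is real, and it
is analytic by \ref{analytic}(3). Then $D(a)=J_a^*Q^{-1}$,
$D(b)=J_b^*Q^{-1}$ is as required.

Otherwise there are unit vectors $\xi_n\in\ell^2(F)$ with $J_a^*\xi_n\to0$ and
$J_b^*\xi_n\to0$. In the first case they are almost invariant under $a^2$,
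and then under $b^3$. In the second they are almost invariant under
$aba^{-1}$ and $[a,b]a^{-1}$. Each pair generates a non-abelian free group.
Such a group is not amenable, so it has no almost invariant vectors in
$\ell^2(F)$.
\end{proof}

\begin{claim}\label{exchange}
Let $F,K$ be f.g.\ free groups.

\noindent
1) If $u\in F$ is regular and $k\in[K,K]$, then some automorphism of $A(F*K)$
fixes $A(K)$ pointwise and takes $u$ to $ku$.

\noindent
2) If $K$ is free on $c,d$, and $u,u'\in F$ are regular with
$u'u^{-1}\in[F,F]$, then some automorphism of $A(F*K)$ takes $u$ to $u'$.
\end{claim}

\begin{proof}
1) Write $k=e^{iS_1}\cdots e^{iS_r}$ by \ref{comm}. By \ref{flow}$(b)$ there
are automorphisms $\theta^l$ fixing $A(K)$ with $\theta^l(u)=e^{iS_l}u$. Take
$\theta^r\circ\dots\circ\theta^1$.

2) Let $y=[c,d]$. By (1) there are automorphisms with $\theta(u)=yu$ and
$\theta'(u')=yu'$. Now reverse the roles of $F$ and $K$. The element
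$y^{-1}=[d,c]$ is regular in $K$. So by (1) some automorphism $\vartheta$
fixes $A(F)$ and takes $y^{-1}$ to $uu'^{-1}y^{-1}$. Then
$\vartheta(yu)=yu'$, and $\theta'^{-1}\vartheta\theta$ is as required.
\end{proof}

\begin{conclusion}\label{primitive}
Let $P$ be free on $a,b,c,d$. Some automorphism of $A(P)$ takes a member of a
basis of $P$ to $a^2b^3$.
\end{conclusion}

\begin{proof}
The pair $\{(ab)^2b,\ ab\}$ is a basis of $\langle a,b\rangle$, and $(ab)^2b$
has the same abelianization as $a^2b^3$. Apply \ref{regular} and
\ref{exchange}(2).
\end{proof}

\begin{conclusion}\label{fp}
For $m\ge2$ the group $\Gamma_m=\langle a,b,c,d,z\mid a^2b^3=z^m\rangle$ is
torsion-free and not free, and $A(\Gamma_m)\cong A(\bbF_4)$. More generally
$A(\Gamma_m*\bbF_n)\cong A(\bbF_{n+4})$.
\end{conclusion}

\begin{proof}
$\Gamma_m$ is the amalgam of $P$ and $\langle z\rangle$ along $a^2b^3=z^m$. So
it is torsion-free and $a,b$ do not commute in it. By \ref{facts}(4) it is
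not free.

By \ref{primitive} and \ref{amalgam}, $A(\Gamma_m)$ is isomorphic to the
algebra of the amalgam of $P$ and $\langle z\rangle$ along $u'=z^m$, where
$u'$ belongs to a basis of $P$. That amalgam is free on $z$ and the three
other basis elements. For the last assertion use \ref{amalgam} with $C=1$.
\end{proof}

\section{Independence, the game and locally free groups}

In this section all groups are countable and locally free. Free products of
such groups are again of this kind.

\begin{definition}
1) A tuple $\bar g=(g_1,\dots,g_n)$ from a f.g.\ free group $F$ is
\emph{independent in $F$} when it freely generates a subgroup and the tuples
$(D(g_1),\dots,D(g_n))$, with $D$ a finite cocycle of $F$, are dense in
$\ell^2_{\bbR}(F)^n$.

\noindent
2) It is \emph{independent in $G$} when it is independent in every f.g.\
subgroup of $G$ containing it. A subgroup with such a basis is an
\emph{independent subgroup} of $G$.
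\end{definition}

\begin{claim}\label{indep}
1) If $\bar g\subseteq F\le F'$ and $\bar g$ is independent in $F'$, then it
is independent in $F$. So independence in $G$ may be tested on any cofinal
family of f.g.\ subgroups.

\noindent
2) If $\bar g$ is independent in $F$ and $F$ is an independent subgroup of
$G$, then $\bar g$ is independent in $G$. In particular this holds for every
basis of $F$.

\noindent
3) If $\bar y$ is independent in $K$ and $g_1,\dots,g_n\in H$ are arbitrary,
then $(y_1g_1,\dots,y_ng_n)$ is independent in $H*K$.

\noindent
4) Every finite subset of $G$ lies in an independent subgroup.
\end{claim}

\begin{proof}
1) The projection $\ell^2(F')\to\ell^2(F)$ commutes with left translations by
$F$, so it takes cocycles to cocycles.

For (2) and (3) note the following. If $\bar g$ is independent in $F\le F'$,
then the values on $\bar g$ of the cocycles $F\to\bbR[F']$ are dense in
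$\ell^2_{\bbR}(F')^n$. Indeed, right translates of cocycles are cocycles, and
$\ell^2(F')$ is the direct sum of right translates of $\ell^2(F)$.

2) Let $F\le F'\le G$ with $F'$ f.g. A cocycle $F\to\bbR[F']$ can be
approximated on a basis of $F$, hence on $\bar g$, by finite cocycles of $F'$.

3) The tuple freely generates a subgroup, as we see by projecting onto $K$.
In a f.g.\ subgroup $H_0*K_0$ use cocycles which vanish on $H_0$. For them
$D(y_jg_j)=D(y_j)$.

4) Take a f.g.\ subgroup of least rank containing the set, and apply
\ref{facts}(5).
\end{proof}

\begin{example}\label{grope}
Let $\Lambda$ be generated by elements $y_\nu$, for $\nu$ a finite binary
sequence, subject to $y_\nu=[y_{\nu0},y_{\nu1}]$. It is perfect. It is the
increasing union of the free groups on $\bar y_n=(y_\nu:|\nu|=n)$.

Each $\bar y_n$ is independent in $\Lambda$. Indeed, if $D(y_{\nu1})=0$ then
$D(y_\nu)=(1-g)D(y_{\nu0})$ with $g=y_{\nu0}y_{\nu1}y_{\nu0}^{-1}$. As $g$
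has infinite order, $1-g$ has dense range. So $\bar y_n$ is independent in
$\langle\bar y_{n+1}\rangle$, and \ref{indep}(1),(2) apply.
\end{example}

Let $D$ be a finite cocycle of a f.g.\ free group $F$, and let $S\in\bbC[K]$
be self-adjoint of trace zero. The flow of $(D,S)$ is defined on $A(F*K_0)$
for every large enough f.g.\ $K_0\le K$. These flows are compatible, being
given by the same series. So we have a flow on $A(F*K)$ satisfying
\ref{flow}.

\begin{claim}\label{extend}
Let $F$ be an independent subgroup of $G$, and let $\theta$ be the time one
map of such a flow on $A(F*K)$. For finite $X\subseteq F$ and
$\varepsilon>0$, some automorphism of $A(G*K)$ fixes $A(K)$ pointwise and is
within $\varepsilon$ of $\theta$ on $X$.
\end{claim}

\begin{proof}
By \ref{indep}(4) write $G$ as the union of independent subgroups
$F=F_0\le F_1\le\cdots$.
\begin{enumerate}
\item[$(*)$] Let $D$ be a finite cocycle of $F_n$, let
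$Z\subseteq A(F_n*K)$ be finite, and let $\eta>0$. Then there is a finite
cocycle $D'$ of $F_{n+1}$ such that the time one maps of $(D,S)$ and $(D',S)$
are within $\eta$ on $Z$.
\end{enumerate}
[Why? It suffices to treat $Z=\bar x$, a basis of $F_n$. Let $\bar U(t)$ and
$\bar U'(t)$ be its images under the two flows. Write
$iS[D(x_j)]x_j=\Phi_j(\bar x)$, where $\Phi_j$ is a non-commutative
$*$-polynomial with coefficients in $\bbC[K]$. By \ref{flow},
\[
\dot U_j=\Phi_j(\bar U),\qquad
\|\dot U'_j-\Phi_j(\bar U')\|\le2\|S\|_1\|D'(x_j)-D(x_j)\|_2 .
\]
The $\Phi_j$ are Lipschitz on tuples of unitaries, with a constant depending
only on $D$ and $S$. By independence the right hand side can be made as small
as we like. Apply Gronwall's inequality.]

Using $(*)$, choose time one maps $\theta^n$ on $A(F_n*K)$, with
$\theta^0=\theta$, and increasing finite sets $Z_n\subseteq A(F_n*K)$ such
that:
\begin{enumerate}
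\item[$(a)$] $X\subseteq Z_0$, and $\bigcup_nZ_n$ is dense in $A(G*K)$;
\item[$(b)$] $(\theta^n)^{-1}(Z_n)\subseteq Z_{n+1}$;
\item[$(c)$] $\theta^{n+1}$ is within $\varepsilon2^{-n-1}$ of $\theta^n$ on
$Z_n\cup(\theta^n)^{-1}(Z_n)$.
\end{enumerate}
The pointwise limit is an isometric endomorphism of $A(G*K)$. It fixes $A(K)$
and is within $\varepsilon$ of $\theta$ on $X$. For $z\in Z_n$ it takes
$(\theta^n)^{-1}(z)$ to within $\varepsilon2^{-n}$ of $z$. So it is onto.
\end{proof}

\begin{claim}\label{small}
Let $F$ be free with a finite basis $a,b,\dots$ of size at least two, and let
$\eta>0$. There are $w\in[F,F]$ and a finite cocycle $D$ such that
$\|D(w)-1\|_2<\eta$, and $\|D(x)\|_2<\eta$ for each basis element $x$.
\end{claim}

\begin{proof}
Our cocycles vanish on all basis elements except $a$.

\smallskip
\noindent\underline{Step A}: We first omit the demand $w\in[F,F]$.

Let $\mu$ be the Marchenko--Pastur law, with density
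$(2\pi)^{-1}\sqrt{(4-x)/x}$ on $(0,4)$. Its moments are the Catalan numbers
${\rm Cat}_r$. It has no atom at $0$, so there is a real polynomial $q$ with
$\int(1-xq(x))^2d\mu<\eta^2$. Fix $N>2\deg q+2$ and put
\[
v_j=ab^{N^j},\qquad p_k=v_1\cdots v_{k-1},\qquad
T=\sum_{k=1}^mp_k,\qquad Y=TT^*/m .
\]
\begin{enumerate}
\item[$(*)$] For $1\le r<N$ we have $\tau(Y^r)\to{\rm Cat}_r$ as
$m\to\infty$.
\end{enumerate}
[Why? $m^r\tau(Y^r)$ counts the solutions of
$p_{k_1}p_{l_1}^{-1}\cdots p_{k_r}p_{l_r}^{-1}=1$ with indices in
$\{1,\dots,m\}$. The exponent sum of $b$ in this word is $\sum_jc_jN^j$, where
$c_j=|\{t:k_t>j\}|-|\{t:l_t>j\}|$. As $|c_j|<N$, in a solution all the $c_j$
vanish. So $\bar l$ is a permutation of $\bar k$.

Discarding $O(m^{r-1})$ solutions, we may assume that the $k_t$ are at least
$3$ and differ pairwise by at least $2$. Then $p_{k_1},\dots,p_{k_r}$ are
obtained by Nielsen moves from $r$ blocks $v_jv_{j+1}\cdots v_{j'}$, taken
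over disjoint intervals with $j'>j$. In a reduced word in such blocks the
second letter $a$ of each block survives, because the exponents $N^j$ are
distinct. So $p_{k_1},\dots,p_{k_r}$ freely generate a subgroup. The equation
then holds iff the matching of the $k$'s with the equal $l$'s is
non-crossing. There are ${\rm Cat}_r$ such matchings.]

Let $w_0=p_{m+1}$ and $D(a)=T^*q(Y)/m$. Then $D(w_0)=TD(a)=Yq(Y)$. By $(*)$,
\[
\|D(w_0)-1\|_2^2\to\int(1-xq(x))^2d\mu<\eta^2,\qquad
\|D(a)\|_2^2=\frac{\tau(Yq(Y)^2)}m\to0 .
\]
So any large $m$ will do.

\smallskip
\noindent\underline{Step B}: Choose $M$ with $M^{-1/2}<\eta/2$. Let $w_0,D_0$
be given by Step A for $\eta/4M$. Put
\[
w=[w_0,b],\qquad g=w_0bw_0^{-1},\qquad
R=\sum_{k<M}(1-k/M)g^k,\qquad D(x)=D_0(x)R .
\]
Then $\|R\|_1\le M$ and $(1-g)R=1-M^{-1}\sum_{k=1}^Mg^k$. Also
$D(w)=(1-g)D_0(w_0)R$. Hence
$\|D(w)-1\|_2\le M^{-1/2}+2M\cdot\eta/4M<\eta$, and $\|D(a)\|_2<\eta$.
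\end{proof}

\begin{claim}\label{move}
Let $\varepsilon>0$. In each of the following, $\theta$ is an automorphism of
$A(G*K)$ fixing $A(K)$ pointwise.

\noindent
1) If $\bar g$ is independent in $G$ and $k_1,\dots,k_n\in[K,K]$, there is
$\theta$ with $\theta(g_j)\approx_\varepsilon k_jg_j$ for all $j$. The same
holds with $g_jk_j$ in place of $k_jg_j$.

\noindent
2) If $G$ is non-abelian, $X\subseteq G$ is finite and $k\in[K,K]$, there are
$w\in[G,G]$ and $\theta$ with $\theta(w)\approx_\varepsilon kw$, and
$\theta(x)\approx_\varepsilon x$ for $x\in X$.
\end{claim}

\begin{proof}
By \ref{comm}, each member of $[K,K]$ is a norm limit of products
$e^{iS_1}\cdots e^{iS_r}$ with $S_l\in\bbC[K]$ self-adjoint of trace zero.
Suppose $\theta,\theta'$ fix $A(K)$, and $\theta(g)\approx_\eta vg$,
$\theta'(g)\approx_{\eta'}v'g$ for unitaries $v,v'\in A(K)$. Then
$\theta'\theta(g)\approx_{\eta+\eta'}vv'g$.

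1) By this remark it suffices to multiply one $g_j$ approximately by one
$e^{iS}$, while approximately fixing the others. On $F=\langle\bar g\rangle$
take the cocycle with value $1$ at $g_j$ and $0$ at the other generators.
Apply \ref{flow} and \ref{extend}. For the second version use the inverses of
the $g_j$, which are independent by \ref{indep}(2).

2) Fix $S_1,\dots,S_r$ with
$k\approx_{\varepsilon/2}e^{iS_1}\cdots e^{iS_r}$. Fix a non-abelian
independent subgroup $F\supseteq X$. Take $w,D$ from \ref{small}, with $\eta$
small relative to $\varepsilon$, to $\sum_l\|S_l\|_1$ and to the lengths of
the members of $X$. By \ref{flow}$(c)$ the time one map of $(D,S_l)$ nearly
fixes $X$ and takes $w$ nearly to $e^{iS_l}w$. Apply \ref{extend} to these
$r$ maps and compose.
\end{proof}

Now for the game. A position is an isomorphism between subalgebras. One
player names an element, which must be nearly covered. The other may change
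the position, provided that finitely many earlier values are nearly kept.

\begin{claim}\label{game}
Let $A,A'$ be separable $C^*$-algebras, and let $\cF$ be a non-empty family
of isomorphisms from $C^*$-subalgebras of $A$ onto $C^*$-subalgebras of $A'$.
Then $A\cong A'$, provided that:
\begin{enumerate}
\item[$\circledast$] for every $\psi\in\cF$, finite subset $Z$ of its graph,
$\varepsilon>0$ and $e\in A$ (respectively $e\in A'$), there is
$\psi_1\in\cF$ whose graph comes within $\varepsilon$ of each point of $Z$,
and whose domain (respectively range) comes within $\varepsilon$ of $e$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $(e_n)$ list countable dense subsets of $A$ and of $A'$, each element
infinitely often. Choose $\psi_n\in\cF$ and finite subsets $Z_n$ of their
graphs so that each point of $Z_n$ is within $2^{-n}$ of $Z_{n+1}$, and $e_n$
is within $2^{-n}$ of the appropriate coordinate of a point of $Z_{n+1}$.

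Let $B\subseteq A\oplus A'$ be the closure of the set of limits of convergent
sequences whose $n$-th term lies in the graph of $\psi_n$. It is a
$C^*$-subalgebra on which both projections are isometric. Each point of $Z_n$
is within $2^{1-n}$ of $B$, so both projections are onto.
\end{proof}

\begin{claim}\label{absorb}
If $G$ is non-abelian and $L$ is perfect, then $A(G)\cong A(G*L)$.
\end{claim}

\begin{proof}
\
\begin{enumerate}
\item[$(*)$] Let $X\subseteq G$ be finite, let $(y_1,\dots,y_r)$ be
independent in $L$, and let $\varepsilon>0$. There are
$w_1,\dots,w_r\in G$ and an automorphism $\vartheta$ of $A(G*L)$ with
$\vartheta(x)\approx_{r\varepsilon}x$ for $x\in X$, and
$\vartheta(w_j)\approx_{(r+1)\varepsilon}y_j$ for all $j$.
\end{enumerate}
[Why? Suppose $w_1,\dots,w_{j-1}$ have been chosen, and let
$X_j=X\cup\{w_1,\dots,w_{j-1}\}$. As $y_j\in[L,L]$, \ref{move}(2) gives
$w_j\in[G,G]$ and $\theta$ fixing $A(L)$ such that
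\[
\theta(w_j)\approx_\varepsilon y_jw_j,\qquad
\theta(x)\approx_\varepsilon x\quad(x\in X_j).
\]
Apply \ref{move}(1) with the roles of the factors reversed. We get $\theta'$
fixing $A(G)$ such that
\[
\theta'(y_j)\approx_\varepsilon y_jw_j^{-1},\qquad
\theta'(y_l)\approx_\varepsilon y_l\quad(l\ne j).
\]
So $\vartheta_j=\theta'\theta$ takes $w_j$ to within $2\varepsilon$ of $y_j$.
It moves the members of $X_j$, and the $y_l$ with $l\ne j$, by at most
$\varepsilon$. Let $\vartheta=\vartheta_1\circ\dots\circ\vartheta_r$.]

Apply \ref{game} to the family of restrictions $\theta{\restriction}A(G)$,
for $\theta$ an automorphism of $A(G*L)$. Only the demand on the range needs
proof. Given $\theta$, $Z$ and $e$, approximate $\theta^{-1}(e)$ by a
$*$-polynomial in a finite $X\subseteq G$ and an independent tuple $\bar y$
of $L$; this is possible by \ref{indep}(4). Enlarge $X$ so that the first
coordinates of the points of $Z$ are approximated by $*$-polynomials in $X$.
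Take $\vartheta$ from $(*)$ with small enough error. Then
$\theta\vartheta{\restriction}A(G)$ is as required.
\end{proof}

Let $\Lambda_0,\Lambda_1,\dots$ be copies of the group in \ref{grope}, and let
$\widehat G=G*\Lambda_0*\Lambda_1*\cdots$. Note that
$\widehat G^{\ab}=G^{\ab}$.

\begin{claim}\label{unique}
1) Every finite tuple from $\widehat G^{\ab}$ is the image of an independent
tuple of $\widehat G$.

\noindent
2) Let $\bar g,\bar g'$ be independent tuples of $\widehat G$ with the same
image in $\widehat G^{\ab}$, and let $\varepsilon>0$. Then some automorphism
of $A(\widehat G)$ takes each $g_j$ to within $\varepsilon$ of $g'_j$.
\end{claim}

\begin{proof}
For each $l$ we have $\widehat G=H*K$, where
$H=G*\Lambda_0*\dots*\Lambda_{l-1}$ and $K$ is the free product of the
remaining factors. The group $K$ is perfect. By \ref{grope} and
\ref{indep}(2),(3) it has an independent tuple $\bar y$ of any given length.

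1) Choose representatives $g_j$, and $l$ so that they lie in $H$. The tuple
$(y_jg_j)_j$ is as required, by \ref{indep}(3).

2) Choose $l$ so that $g_j,g_j'\in H$ and $g'_jg_j^{-1}\in[H,H]$. Let
$\eta=\varepsilon/3$. By \ref{move}(1) there are automorphisms with
$\theta(g_j)\approx_\eta y_jg_j$ and $\theta'(g'_j)\approx_\eta y_jg'_j$.
Reversing the roles of $H$ and $K$, there is $\vartheta$ fixing $A(H)$ with
$\vartheta(y_j)\approx_\eta y_jg'_jg_j^{-1}$. Take
$\theta'^{-1}\vartheta\theta$.
\end{proof}

\begin{theorem}\label{class}
Countable non-abelian locally free groups $G,G'$ satisfy $A(G)\cong A(G')$ iff
$G^{\ab}\cong G'^{\ab}$.
\end{theorem}

\begin{proof}
By \ref{facts}(3) and the continuity of $K_1$ we have
$K_1(A(G))\cong G^{\ab}$. This gives one implication.

For the other, fix an isomorphism
$\alpha:\widehat G^{\ab}\to\widehat{G'}{}^{\ab}$. By \ref{absorb} it suffices
to show that $A(\widehat G)\cong A(\widehat{G'})$. Call $\varphi$ a
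\emph{match} if it is an isomorphism from an independent subgroup of
$\widehat G$ onto an independent subgroup of $\widehat{G'}$ which is
compatible with $\alpha$. A match induces an isomorphism of the two
subalgebras, also written $\varphi$. Let $\cF$ consist of the maps
$\theta'\varphi\theta^{-1}$, where $\varphi$ is a match and $\theta,\theta'$
are automorphisms of $A(\widehat G),A(\widehat{G'})$. The match between the
trivial subgroups shows that $\cF\ne\emptyset$. By symmetry it suffices to
check \ref{game}$\circledast$ for $e\in A(\widehat G)$.

Let $\psi=\theta'\varphi\theta^{-1}$, and let $\bar g$ be a basis of the
domain $F$ of the match $\varphi$. By \ref{indep}(4) choose an independent
subgroup $F_1\ge F$ such that $A(F_1)$ comes within $\varepsilon$ of
$\theta^{-1}(e)$. By \ref{unique}(1) there is a match $\varphi_1$ with domain
$F_1$.

The tuple $\bar g$ is independent in $F_1$. So $\varphi_1(\bar g)$ is
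independent in $\varphi_1(F_1)$, and hence in $\widehat{G'}$ by
\ref{indep}(2). It has the same image in the abelianization as
$\varphi(\bar g)$. By \ref{unique}(2) there is an automorphism $\vartheta$
with $\vartheta\varphi_1(\bar g)$ as close as we like to $\varphi(\bar g)$.
Then $\psi_1=\theta'\vartheta\varphi_1\theta^{-1}\in\cF$ is as close as we like
to $\psi$ on any given finite set, and its domain comes within $\varepsilon$
of $e$.
\end{proof}

\begin{conclusion}\label{free}
For $2\le n\le\aleph_0$ we have $A(\bbF_n)\cong A(\bbF_n*\Lambda)$. The group
$\bbF_n*\Lambda$ is torsion-free, and it is not free, since it has a
non-trivial perfect subgroup. So $\bbF_n$ is not $C^*$-superrigid.
\end{conclusion}

This conclusion needs only \ref{absorb}. It does not depend on
\ref{facts}(5), because for $\bbF_n$ and $\Lambda$ the independent subgroups
required by \ref{indep}(4) are given explicitly.

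\section{Groups with ladders}

We now repeat \ref{primitive} along $\omega$-sequences.

\begin{definition}
Let $W$ be a set of countable limit ordinals. For $\delta\in W$ fix an
increasing sequence $\langle\eta_\delta(n):n<\omega\rangle$ of successor
ordinals with limit $\delta$. Define an increasing continuous chain of groups
$\langle G_\alpha:\alpha\le\omega_1\rangle$, and put $G^W=G_{\omega_1}$:
\begin{enumerate}
\item[$(a)$] $G_0=1$, and $G_{\alpha+1}=G_\alpha*\langle y_\alpha\rangle$ for
$\alpha\notin W$;
\item[$(b)$] for $\delta\in W$, the group $G_{\delta+1}$ is generated by
$G_\delta$ and new elements $a_n,b_n,c_n,d_n$ $(n<\omega)$, subject to
\[
a_n=y_{\eta_\delta(n)}\,a_{n+1}^2b_n^3\qquad(n<\omega).
\]
\end{enumerate}
\end{definition}

In clause $(b)$ let $B_n=G_\delta*\langle b_l,c_l,d_l:l<n\rangle$, and let
$H_n=B_n*\langle a_n\rangle$, the new letters being free. Then
\[
H_n=B_n*\langle a_{n+1}^2b_n^3\rangle\ \le\
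B_n*\langle a_{n+1},b_n,c_n,d_n\rangle=H_{n+1},
\]
and $G_{\delta+1}=\bigcup_nH_n$. In particular $G_\delta$ embeds in
$G_{\delta+1}$.

\begin{claim}\label{same}
$A(G^W)\cong A(\bbF_{\aleph_1})$.
\end{claim}

\begin{proof}
Call an inclusion $H\le H'$ \emph{$C^*$-free} if, for some free group $E$, the
inclusion of $A(H)$ extends to a trace preserving isomorphism
$A(H*E)\to A(H')$. By \ref{amalgam} with $C=1$, such inclusions can be
composed. The isomorphisms so obtained extend one another, so we may also
pass to unions of continuous chains.

By \ref{primitive} and \ref{amalgam}, each $H_n\le H_{n+1}$ is $C^*$-free,
with $E$ of rank three. The inclusions $G_\delta\le H_0$, and
$G_\alpha\le G_{\alpha+1}$ for $\alpha\notin W$, are trivially so. Hence
$1\le G^W$ is $C^*$-free, with $E$ of rank $\aleph_1$.
\end{proof}

\begin{claim}\label{factor}
Let $\alpha<\beta<\omega_1$.

\noindent
1) If $\alpha\notin W$, then $G_\beta$ is the free product of $G_\alpha$ and a
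free group. In particular $G_\beta$ is free.

\noindent
2) If $\alpha\in W$, then $G_\alpha$ is not a free factor of $G_\beta$.
\end{claim}

\begin{proof}
1) By induction on $\beta$. At a limit $\beta$ use a cofinal sequence of
successor ordinals. The only other non-trivial case is $\beta=\delta+1$ with
$\delta\in W$. Let $n_0$ be least with $\eta_\delta(n_0)\ge\alpha$. Apply the
induction hypothesis along
\[
\alpha\le\eta_\delta(n_0)<\eta_\delta(n_0)+1\le\eta_\delta(n_0+1)<\cdots .
\]
We find that $G_\delta$ is the free product of $G_\alpha$ and a free group
with a basis containing the $y_{\eta_\delta(n)}$ for $n\ge n_0$. The relations
with $n\ge n_0$ eliminate these generators, and the remaining relations
eliminate $a_0,\dots,a_{n_0-1}$.

2) Otherwise the quotient of $G_\beta$ by the normal closure of $G_\alpha$ is
free. By (1) for $\alpha+1$, this quotient contains
\[
Q=\langle a_n,b_n,c_n,d_n\ (n<\omega)\mid a_n=a_{n+1}^2b_n^3\rangle .
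\]
So $Q$ is free, and $a_0$ lies in a f.g.\ free factor $E$ of $Q$.

The word $a^2b^3$ lies in no proper free factor of $\langle a,b\rangle$.
Indeed, by its exponent sums it would generate that factor. Then
$\langle a,b\mid a^2b^3\rangle$ would be cyclic, whereas it maps onto the
symmetric group $S_3$.

By Kurosh's theorem, $E\cap\langle a_{n+1},b_n\rangle$ is a free factor of the
rank two free group $\langle a_{n+1},b_n\rangle$. So $a_n\in E$ implies
$a_{n+1},b_n\in E$, and all the $b_n$ lie in $E$. They are linearly
independent in $Q^{\ab}$, while $E$ is f.g., a contradiction.
\end{proof}

\begin{conclusion}\label{ladders}
There are $2^{\aleph_1}$ pairwise non-isomorphic groups of cardinality
$\aleph_1$ whose countable subgroups are free and whose reduced
$C^*$-algebras are isomorphic to $A(\bbF_{\aleph_1})$.
\end{conclusion}

\begin{proof}
An isomorphism $G^W\to G^{W'}$ maps the $\alpha$-th group of the first chain
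onto the $\alpha$-th group of the second for a club of $\alpha<\omega_1$. By
\ref{factor}, $W$ and $W'$ agree on this club. There are $2^{\aleph_1}$ sets
of countable limit ordinals with pairwise stationary symmetric differences.
Apply \ref{same} and \ref{factor}(1).
\end{proof}

\begin{discussion}
1) All our groups contain $\bbF_2$, and \ref{regular} and \ref{small} depend
on this. We say nothing about amenable torsion-free groups, or about full
group $C^*$-algebras.

\noindent
2) For $n\ge4$, \ref{fp} gives $\bbF_n$ a finitely presented partner. For
$n=2,3$ the partner in \ref{free} is not finitely generated, and I do not
know whether a finitely generated one exists.
\end{discussion}

\begin{thebibliography}{OAI}

\bibitem[CI]{CI} I. Chifan and A. Ioana, \emph{Amalgamated free product
rigidity for group von Neumann algebras}, Adv. Math. 329 (2018).

\bibitem[DHR]{DHR} K. Dykema, U. Haagerup and M. R{\o}rdam, \emph{The stable
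rank of some free product $C^*$-algebras}, Duke Math. J. 90 (1997).

\bibitem[ER]{ER} C. Eckhardt and S. Raum, \emph{$C^*$-superrigidity of 2-step
nilpotent groups}, Adv. Math. 338 (2018).

\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a non nuclear
$C^*$-algebra, which has the metric approximation property}, Invent. Math. 50
(1979).

\bibitem[Hi]{Hi} G. Higman, \emph{Almost free groups}, Proc. London Math. Soc.
(3) 1 (1951).

\bibitem[HP]{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem
for infinite reduced free products}, arXiv:2602.10220.

\bibitem[JZ]{JZ} A. Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup
rigid}, arXiv preprint, 2024.

\bibitem[LS]{LS} R. C. Lyndon and M. P. Sch\"utzenberger, \emph{The equation
$a^M=b^Nc^P$ in a free group}, Michigan Math. J. 9 (1962).

\bibitem[Me]{Me} A. H. Mekler, \emph{How to construct almost free groups},
Canad. J. Math. 32 (1980).

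\bibitem[OAI]{OAI} OpenAI, preprint on the isomorphism of the free group
factors, 2026.

\bibitem[PV]{PV} M. Pimsner and D. Voiculescu, \emph{$K$-groups of reduced
crossed products by free groups}, J. Operator Theory 8 (1982).

\bibitem[Ri]{Ri} M. A. Rieffel, \emph{The homotopy groups of the unitary
groups of non-commutative tori}, J. Operator Theory 17 (1987).

\bibitem[Sh]{Sh} S. Shelah, \emph{Theories with EF-equivalent non-isomorphic
models}, Sh:897, arXiv, 2007.

\bibitem[Vo]{Vo} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not.
(2002).

\end{thebibliography}

\end{document}
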